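\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\tr}{tr}

\title[Spatial random permutations and Gaussian angles]{Long cycles of spatial random permutations and angles of vector valued Gaussian fields}
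\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the Feynman--Kikuchi model of liquid helium, a permutation $\pi$ of $\Z^d$ has weight $\exp(-\alpha\sum_x|x-\pi(x)|^2)$. Infinite cycles are expected to appear for small $\alpha$ when $d\geq3$, and never when $d=2$. We prove both statements, for this model and for a large class of positive definite jump weights. The planar result holds on general point sets, Poisson samples included. On $\Z^2$ it comes with a power-law bound at every $\alpha$.

Cycle probabilities are written as correlations of the angles of a two-component Gaussian field, tilted by a function of its norms. In the plane we apply a Mermin--Wagner argument to these angles after an exploration, following an idea that Aru, Garban and Sep\'ulveda introduced for exit sets of the free field. In higher dimensions we order the angles by means of a double-dimer inequality, which takes the place of reflection positivity.

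For jump weights given by the massive Green function, we also show that planar permutations undergo a Berezinskii--Kosterlitz--Thouless transition.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Spatial random permutations.}
Let $X\subset\R^d$ be finite and let $\alpha>0$. Consider the probability measure on permutations of $X$ given by
\begin{equation}\label{e.FK}
\P(\pi)\propto\exp\Big(-\alpha\sum_{x\in X}|x-\pi(x)|^2\Big).
\end{equation}
It goes back to Feynman's theory of the $\lambda$-transition of helium \cite{Fey}, in which $\alpha$ is proportional to the temperature and the superfluid phase is signalled by long cycles. Kikuchi \cite{Kik} studied the case where the atoms sit on a lattice. For large $\alpha$ the cycles on $\Z^d$ are finite \cite{GRU,AFGL}. For small $\alpha$ the picture depends on the dimension.
\begin{itemize}
\item $d=1$. Biskup and Richthammer \cite{BR} classified the Gibbs measures. Infinite cycles occur only if the boundary condition imposes a flux.
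\item $d=2$. All cycles are expected to be finite for every $\alpha>0$. The simulations of Betz \cite{Betz} also indicate a Berezinskii--Kosterlitz--Thouless (BKT) transition between exponential and polynomial tails.
\item $d\geq3$. Cycles occupying a positive fraction of the volume are expected for small $\alpha$. This is supported by the simulations of Gandolfo, Ruiz and Ueltschi \cite{GRU} and of Grosskinsky, Lovisolo and Ueltschi \cite{GLU}.
\end{itemize}
To our knowledge, finiteness for $d=2$ and long cycles for $d\geq3$ have both remained open. This paper proves them.

Results of this type are known for two neighbouring families of models. If one integrates over the positions of the points, one obtains the ideal Bose gas and its relatives, which can be solved in Fourier space \cite{Suto,BU,EP}. That structure is lost for fixed points. If one keeps the lattice but allows only nearest-neighbour jumps, the model is reflection positive. This gives long-range order and long loops for $d\geq3$ (Taggi \cite{Taggi}, Quitmann and Taggi \cite{QT,QT2}) and decay of two-point functions for $d=2$ (Taggi and Wu \cite{TW}). Klippel, Taggi and Wu \cite{KTW} recently carried the reflection positivity method over to long-range weights. These are the closest results to ours. The weight in \eqref{e.FK} does not satisfy the usual reflection positivity condition, since the kernel $(s,t)\mapsto e^{-\alpha(s+t)^2}$ has negative $2\times2$ principal minors.

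\subsection*{Angles of vector valued Gaussian fields.}
Aru, Garban and Sep\'ulveda \cite{AGS} proved that the exit sets of a planar free field with at least two components are degenerate. Their key observation is that conditioning on an exploration which only sees the norms leaves the rotation symmetry intact. The angles then form a spin model with random couplings. A Mermin--Wagner argument applies to them uniformly in the explored set, provided one has uniform moment bounds on the norms.

We use this scheme for permutations. The partition function of \eqref{e.FK} is the permanent of a positive semidefinite matrix. It therefore equals $\bE\prod_x|\phi_x|^2$ for a Gaussian field $\phi:X\to\R^2$. This classical formula was applied to one-dimensional permutations by Fyodorov and Muirhead \cite{FM}. The tilt $\prod_x|\phi_x|^2$ only involves the norms, and under the tilted law the angles $\theta_x$ satisfy
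\[
\P(x\text{ and }y\text{ lie on the same cycle})=\tfrac12\av{\cos2(\theta_x-\theta_y)},\qquad x\neq y.
\]
Decay of this quantity would not exclude infinitely many infinite cycles. So we first explore a random half of the cycles that reach a distant set, and run the Mermin--Wagner argument on the remaining points. The moments that we need are negative moments of the norms, and they are controlled by the fixed points of $\pi$.

For $d\geq3$ we show that the same angles are ordered. The extra input is an $\ell^2$ bound on the gradient of the monomer correlation (Proposition~\ref{p.IR}). It plays the role of the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}.

\subsection*{Main results.}
A \emph{weight matrix} on a finite set $X$ is a symmetric positive semidefinite matrix $W$ with nonnegative entries and $W_{xx}\geq1$. For $\kappa\geq1$ we consider the law
\[
\P_{X,\kappa}(\pi)\propto\kappa^{\cyc(\pi)}\prod_{x\in X}W_{x\pi(x)},
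\]
where $\cyc(\pi)$ is the number of cycles. We omit $\kappa$ when it equals $1$. The cycle of $x$ is $\cC_x$. We write $x\lr y$ if $y\in\cC_x$, and $x\lr S$ if $\cC_x$ meets $S$. Let $B_R=\{x:|x|<R\}$.

Call $w:\R^d\to[0,\infty)$ \emph{admissible} if it is continuous and positive definite, $w(0)=1$, and $w(x)\leq C(1+|x|)^{-d-3}$. Given a range $\ell>0$, we use the weight matrices
\[
W_{xy}=w\Big(\frac{x-y}\ell\Big)\ \text{ on }X\subset\R^d,\qquad
W_{xy}=\sum_{n\in\Z^d}w\Big(\frac{x-y+Ln}\ell\Big)\ \text{ on }\T_L=(\Z/L\Z)^d.
\]
The functions $e^{-|x|^\gamma}$ with $0<\gamma\leq2$ are admissible. The model \eqref{e.FK} is the case $\gamma=2$, $\alpha=\ell^{-2}$.

Our first result says that planar cycles are finite at every temperature.

\begin{theorem}\label{th.plane}
Let $d\leq2$, let $w$ be admissible, and let $\ell>0$ and $\kappa\geq1$. Let $\mathcal X\subset\R^d$ be a deterministic or random set such that the number of its points in a unit cube has uniformly bounded third moment. Then there is $C<\infty$ such that for all $R\geq4$,
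\[
\E\Big[\sup_{X\subset\mathcal X\text{ finite}}\ \max_{o\in X\cap B_{\sqrt R}}\P_{X,\kappa}(\cC_o\not\subset B_R)\Big]\leq\frac C{\sqrt{\log R}}.
\]
The same bound holds for $\sup_L\P_{\T_L,\kappa}(\cC_0\not\subset B_R)$.
\end{theorem}

\begin{remark}
One may take for $\mathcal X$ a lattice or a Poisson process of any intensity. By Fatou's lemma and monotonicity in $R$, almost surely $\sup_X\P_{X,\kappa}(\cC_o\not\subset B_R)\to0$ for every $o\in\mathcal X$. Hence subsequential limits exist as $X\uparrow\mathcal X$, and each of them is a permutation of $\mathcal X$ with only finite cycles.
\end{remark}

Our second result gives macroscopic cycles in higher dimensions.

\begin{theorem}\label{th.space}
Let $d\geq3$, let $w$ be admissible and let $\eps>0$. There is $\ell_0$ such that for every $\ell\geq\ell_0$, all sufficiently large $L$ and all $x\neq y$ in $\T_L$,
\[
\tfrac12-\eps\leq\P_{\T_L}(x\lr y)\leq\tfrac12 .
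\]
In particular $\E|\cC_0|\geq(\frac12-\eps)L^d$.
\end{theorem}

The constant $\frac12$ is the value for a uniform permutation. Together, the two theorems determine the dimensions in which infinite cycles occur.

\begin{corollary}\label{c.iff}
Let $w$ be admissible. As $L\to\infty$, the laws $\P_{\T_L}$ have subsequential local limits, which are random permutations of $\Z^d$. If $d\leq2$, then for every $\ell$ all cycles of every limit are a.s.\ finite. If $d\geq3$ and $\ell$ is large, then in every limit $\cC_0$ is infinite with positive probability.
\end{corollary}

Our last result concerns the rate of decay on $\Z^2$. Let $g_m(x)=(m^2-\Delta)^{-1}(0,x)$, where $\Delta$ is the graph Laplacian of $\Z^2$, and let $\Lambda_n=[-n,n]^2\cap\Z^2$.

\begin{theorem}\label{th.BKT}
Let $W_{xy}=W(x-y)$, where $W:\Z^2\to[0,\infty)$ is even, $W(0)=1$, $\sum_x|x|^2W(x)<\infty$, and the Fourier series of $W$ is strictly positive.
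\begin{enumerate}
\item[i)] There is $\eta>0$ such that $\P_{X,\kappa}(\cC_0\not\subset B_R)\leq2\kappa R^{-\eta}$ for all finite $X\subset\Z^2$ containing $0$, all $\kappa\geq1$ and all $R\geq2$.
\item[ii)] Take $W=g_m/g_m(0)$. If $m>2$, then $|\cC_0|$ has an exponential tail under $\P_X$, uniformly in $X$. If $m$ is small enough, there is $c>0$ such that
\[
\liminf_{n\to\infty}\P_{\Lambda_n}(0\lr x)\geq c|x|^{-2}\qquad\text{for all }x\neq0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Item i) covers \eqref{e.FK} for every $\alpha>0$, by Poisson summation. It also covers the weights of item ii). For these weights, polynomial upper and lower bounds thus hold at small $m$, which is a BKT phase.
\end{remark}

\begin{remark}
We do not prove the polynomial lower bound for Gaussian weights. Theorem~\ref{th.space} uses translation invariance, so it does not cover Poisson points. Cycle weights $\kappa<1$ are outside the scope of the method.
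\end{remark}

\section{Setup and preliminaries}\label{s.prelim}

\subsection{The tilted Gaussian field.}
Fix a weight matrix $W$ on $X$. Let $u,v$ be independent centred Gaussian vectors with covariance $W/2$, and denote their expectation by $\bE$. Set
\[
\phi_x=u_x+iv_x=|\phi_x|e^{i\theta_x},\qquad\nabla_x=(\partial_{u_x},\partial_{v_x}).
\]
Then $\bE[\phi_x\bar\phi_y]=W_{xy}$ and $\bE[\phi_x\phi_y]=0$. The constants $c,C$ may change from line to line.

\begin{definition}\label{d.tilt}
For $Y,S\subset X$, let $Q_x=u_x^2$ if $x\in S$ and $Q_x=|\phi_x|^2$ otherwise. Define
\[
H=\prod_{x\in Y}Q_x,\qquad Z=\bE[H],\qquad\av{F}_{Y,S}=\bE[FH]/Z.
\]
\end{definition}

Thus the tilt is invariant under rotations of $\phi_x$ for each $x\notin S$.

\subsection{Cycles and angles.}
A \emph{coloured permutation} of $Y$ is a permutation whose cycles are painted red or blue. Give it the weight $2^{-\cyc(\pi)}\prod_xW_{x\pi(x)}$. Let $\nu_{Y,S}$ be the resulting probability measure on the coloured permutations in which all points of $Y\cap S$ are red. Put $c_x=1$ if $x$ is red and $c_x=-1$ if it is blue.

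\begin{lemma}\label{l.colour}
The partition function of $\nu_{Y,S}$ is $Z$. For every $T\subset Y\setminus S$,
\[
\nu_{Y,S}\Big[\prod_{x\in T}c_x\Big]=\Big\langle\prod_{x\in T}\cos2\theta_x\Big\rangle_{Y,S}.
\]
\end{lemma}

\begin{proof}
For a small diagonal matrix $t$ we have
\[
\bE\big[e^{\sum_xt_xu_x^2}\big]=\det(1-tW)^{-1/2}=\exp\Big(\sum_{n\geq1}\frac{\tr(tW)^n}{2n}\Big).
\]
The coefficient of $\prod_{x\in I}t_x$ gives the standard formula
\[
\bE\prod_{x\in I}u_x^2=\sum_{\pi\in\mathfrak S(I)}2^{-\cyc(\pi)}\prod_{x\in I}W_{x\pi(x)}.
\]
For $x\notin S$ we have $Q_x=u_x^2+v_x^2$ and $Q_x\cos2\theta_x=u_x^2-v_x^2$. Expand the products, and call $x$ red or blue according as $u_x^2$ or $v_x^2$ is chosen.
\end{proof}

\begin{proposition}\label{p.angles}
For $x\neq y$ in $X$,
\begin{equation}\label{e.two}
\P_X(x\lr y)=\tfrac12\av{\cos2(\theta_x-\theta_y)}_{X,\emptyset}.
\end{equation}
For $\kappa\geq1$, $S\subset X$ and $o\in X\setminus S$,
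\begin{equation}\label{e.arm}
\P_{X,\kappa}(o\lr S)\leq2\kappa\max_{o\in Y\subset X}\av{\cos2\theta_o}_{Y,S}.
\end{equation}
\end{proposition}

\begin{proof}
Under $\nu_{X,\emptyset}$ the permutation has law $\P_X$, and its cycles are coloured by fair coins. So $\P_X(x\lr y)=\nu_{X,\emptyset}[c_xc_y]=\av{\cos2\theta_x\cos2\theta_y}_{X,\emptyset}$. A global rotation by $\pi/4$ turns both cosines into sines, and \eqref{e.two} follows.

Now sample $\pi$ from $\P_{X,\kappa}$. Independently paint each cycle red with probability $1/(2\kappa)$, blue with probability $1/(2\kappa)$, and grey otherwise. Explore all the grey cycles and all the blue cycles that meet $S$. Let $Y$ be the set of unexplored points. The weights factorize over cycles, so given the exploration, the configuration on $Y$ has law $\nu_{Y,S}$.

Under this law the cycles that meet $S$ are red and the others have fair colours. Hence, if $o\in Y$,
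\[
\nu_{Y,S}(o\lr S)=\nu_{Y,S}[c_o]=\av{\cos2\theta_o}_{Y,S}.
\]
Finally, $\{o\in Y,\ o\lr S\}$ is the event that $\cC_o$ is red and meets $S$. It has probability $\P_{X,\kappa}(o\lr S)/(2\kappa)$.
\end{proof}

\subsection{Negative moments of the norms.}
We have no control on the geometry of $Y$, so all estimates must be uniform in it.

\begin{lemma}\label{l.mom}
For $T\subset Y$ we have $\av{\prod_{x\in T}Q_x^{-1}}_{Y,S}\leq2^{|T|}$. If $\mathcal D$ is a product of at most four of the derivatives $\partial_{u_x},\partial_{v_x}$, then $\bE|\mathcal DH|\leq CZ$ for a universal constant $C$.
\end{lemma}

\begin{proof}
The first quantity is the ratio of the partition functions on $Y\setminus T$ and on $Y$. A configuration on $Y\setminus T$ extends to $Y$ by adding red fixed points, each of weight $W_{xx}/2\geq1/2$. This proves the first bound.

Next, $|\nabla_xQ_x|=2Q_x^{1/2}$, the second derivatives of $Q_x$ are at most $2$, and the higher ones vanish. So $|\mathcal DH|\leq CH\prod_{x\in T}(1+Q_x^{-1})$, where $T$ is the set of points appearing in $\mathcal D$.
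\end{proof}

\subsection{The monomer correlation.}
Let $G_{xy}$ be the permanent of $W$ with row $x$ and column $y$ deleted, divided by $\per W$. Then
\begin{equation}\label{e.jump}
\P_X(\pi(x)=y)=W_{xy}G_{xy}.
\end{equation}

\begin{lemma}\label{l.G}
The matrix $G$ is symmetric and positive semidefinite, with entries in $[0,1]$. Moreover $\av{\phi_x\bar\phi_y}_{X,\emptyset}=(W+WGW)_{xy}$.
\end{lemma}

\begin{proof}
Symmetry and nonnegativity are clear. By Wick's formula, $\bE[\prod_j\phi_{x_j}\bar\phi_{y_j}]=\per(W_{x_iy_j})_{i,j}$. Thus $G_{xy}=\av{\phi_x^{-1}\bar\phi_y^{-1}}_{X,\emptyset}$ is a Gram matrix. Its diagonal is at most $1$ by \eqref{e.jump}, and so are all its entries. In the Wick expansion of $\bE[\phi_x\bar\phi_yH]$, the two extra factors are either paired together or paired with factors of $H$. These cases give $W$ and $WGW$.
\end{proof}

\section{Planar cycles are finite}\label{s.plane}

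Here we prove Theorem~\ref{th.plane}. It follows from an inequality that holds for every weight matrix. For $f:X\to\R$ put
\[
D_x=\sum_{y\in X}W_{xy},\qquad\cE(f)=\sum_{x,y\in X}D_xW_{xy}(f_x-f_y)^2.
\]

\begin{proposition}\label{p.MW}
There is a universal constant $C$ such that, if $f_o=1$ and $f=0$ on $S$, then for all $\kappa\geq1$
\[
\P_{X,\kappa}(o\lr S)\leq C\kappa\sqrt{\cE(f)}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th.plane}]
Take $S=X\setminus B_R$, and let $f_x$ be $2-2\log|x|/\log R$ truncated to $[0,1]$. Then $f=1$ on $B_{\sqrt R}$ and $f=0$ on $S$. For $|x|\leq|y|$,
\[
|f_x-f_y|\leq\frac{2|x-y|}{\log R}\cdot\frac{\mathbf 1_{|x|<R}}{\max(\sqrt R,|x|)}.
\]
The energy $\cE(f)$ increases with $X$, so it is enough to bound it for $X=\mathcal X$.

Let $n_i$ be the number of points in $i+[0,1)^d$, for $i\in\Z^d$. By H\"older's inequality $\E[n_in_jn_k]$ is uniformly bounded. Expanding $D_x$ and using the decay of $w$, we get
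\[
\E[\cE(f)]\leq\frac C{(\log R)^2}\sum_{|i|\leq2R}\frac1{(1+|i|)^2}\sum_{j}(1+|i-j|)^{-d-1}\leq\frac C{\log R},
\]
because $d\leq2$. We conclude by Proposition~\ref{p.MW} and Jensen's inequality. On $\T_L$ the same computation applies, with $|x|$ the distance to $0$ in the torus.
\end{proof}

\subsection{Mermin--Wagner theorem on the unexplored set.}
Unlike in \cite{AGS}, the couplings between the angles have no sign, and $W$ need not be invertible. We therefore use the infinitesimal form of the argument, due to Mermin \cite{Mer}, and integrate by parts so that only $W$ appears.

\begin{proof}[Proof of Proposition~\ref{p.MW}]
By \eqref{e.arm} it suffices to fix $Y\ni o$ and show that $\av{\cos2\theta_o}\leq C\sqrt{\cE(f)}$, where $\av\cdot=\av\cdot_{Y,S}$. All sums below are over $Y$.

\smallskip\noindent\textbf{Step 1. A Ward identity.}
Introduce the operators
\[
\cR=\sum_xf_x(u_x\partial_{v_x}-v_x\partial_{u_x})=\sum_xf_x\partial_{\theta_x},\qquad
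K_{xy}=\partial_{v_x}\partial_{u_y}-\partial_{u_x}\partial_{v_y}.
\]
Orient each pair $e=\{x,y\}$ of distinct points arbitrarily, and set
\[
b_e=W_{xy}(f_x-f_y),\qquad\cK=\tfrac12\sum_eb_eK_e,\qquad\sigma_x=\sum_{e\ni x}|b_e|.
\]
By Cauchy--Schwarz, $\sum_x\sigma_x^2\leq\cE(f)$.

Gaussian integration by parts reads $\bE[u_xP]=\frac12\sum_yW_{xy}\bE[\partial_{u_y}P]$, and likewise for $v$. Since $K_{yx}=-K_{xy}$, it gives
\begin{equation}\label{e.ward}
\bE[\cR P]=\tfrac12\sum_{x,y}f_xW_{xy}\bE[K_{xy}P]=\bE[\cK P]
\end{equation}
for every polynomial $P$. Note that $\cR H=0$, because $f$ vanishes on $S$.

\smallskip\noindent\textbf{Step 2. Reduction to a current.}
Let $J=\cK H/H$. Apply \eqref{e.ward} to the polynomial
\[
P=H\sin2\theta_o=2u_ov_o\prod_{x\neq o}Q_x,
\]
for which $\cR P=2H\cos2\theta_o$. If $o\notin e$, then $K_eP=\sin2\theta_o\,K_eH$. If $e=\{o,y\}$, then $|K_eP|$ and $|K_eH|$ are both at most $4H(Q_oQ_y)^{-1/2}$. By Lemma~\ref{l.mom},
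\begin{equation}\label{e.bog}
2\av{\cos2\theta_o}\leq\av{J\sin2\theta_o}+C\sigma_o\leq\av{J^2}^{1/2}+C\sqrt{\cE(f)}.
\end{equation}

\smallskip\noindent\textbf{Step 3. The current is small.}
Put $k_e=K_eH/H$, so that $J=\frac12\sum_eb_ek_e$. If $e$ and $e'$ are disjoint, then $K_eK_{e'}H=k_ek_{e'}H$, since $H$ is a product over points. For arbitrary $e,e'$, Lemma~\ref{l.mom} gives
\[
\av{k_e^2}\leq16\Big\langle\prod_{x\in e}Q_x^{-1}\Big\rangle\leq64,\qquad\bE|K_eK_{e'}H|\leq CZ.
\]
Therefore
\[
\big|\av{J^2}-Z^{-1}\bE[\cK^2H]\big|\leq C\sum_{e\cap e'\neq\emptyset}|b_e||b_{e'}|\leq C\sum_x\sigma_x^2\leq C\cE(f).
\]

The relations $[\partial_{\theta_x},\partial_{u_x}]=-\partial_{v_x}$ and $[\partial_{\theta_x},\partial_{v_x}]=\partial_{u_x}$ imply that $[\cR,K_{xy}]=(f_x-f_y)\nabla_x\cdot\nabla_y$. Using \eqref{e.ward} with $P=\cK H$, and then $\cR H=0$, we find
\[
\bE[\cK^2H]=\bE\big[[\cR,\cK]H\big]=\tfrac12\sum_{\{x,y\}}W_{xy}(f_x-f_y)^2\,\bE[\nabla_x\cdot\nabla_yH]\leq CZ\cE(f).
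\]
The last step uses Lemma~\ref{l.mom} and $D_x\geq1$. Hence $\av{J^2}\leq C\cE(f)$, and \eqref{e.bog} finishes the proof.
\end{proof}

\section{Cycles are macroscopic in dimensions three and higher}\label{s.space}

We turn to Theorem~\ref{th.space}. Throughout this section $X=\T_L$, $N=L^d$, $\kappa=1$ and $\av\cdot=\av\cdot_{X,\emptyset}$. We view $W$ and $G$ as even functions on $\T_L$, and write $\hat F(k)=\sum_xF(x)e^{-ik\cdot x}$ for $k\in\frac{2\pi}L\T_L$.

By Lemma~\ref{l.G} and \eqref{e.jump},
\begin{equation}\label{e.sum}
\hat W\geq0,\qquad\hat G\geq0,\qquad\frac1N\sum_k\hat W(k)\hat G(k)=1.
\end{equation}
Define
\[
\rho=\hat W(0),\qquad\delta=\frac1N\sum_{k\neq0}\hat W(k)\hat G(k).
\]
The quantity $\rho$ does not depend on $L$, and $\rho\sim\ell^d\int w$ as $\ell\to\infty$. The proof has three parts.
\begin{itemize}
\item In Subsection~\ref{ss.IR} we bound the oscillations of $G$ by superposing two independent permutations.
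\item In Subsection~\ref{ss.modes} we deduce that the zero mode carries almost all of the sum in \eqref{e.sum}.
\item In Subsection~\ref{ss.align} we show that this aligns the angles.
\end{itemize}
The last two parts are the following statements.

\begin{proposition}\label{p.delta}
If $d\geq3$, then $\lim_{\ell\to\infty}\limsup_{L\to\infty}\delta=0$.
\end{proposition}

\begin{proposition}\label{p.align}
There is a universal constant $C$ such that for all $x,y\in\T_L$,
\[
\av{1-\cos2(\theta_x-\theta_y)}\leq C\Big(\delta+\frac{W(0)}\rho+\frac1N\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th.space} and Corollary~\ref{c.iff}]
Since $W(0)\to1$ as $L\to\infty$, the theorem follows from the two propositions and \eqref{e.two}.

By \eqref{e.jump} and Lemma~\ref{l.G}, $\P_{\T_L}(\pi(x)=y)\leq W_{xy}$. So the jumps of $\pi$ and of $\pi^{-1}$ are tight as $L\to\infty$. Subsequential local limits therefore exist and are bijections of $\Z^d$. For $d\leq2$ we apply Theorem~\ref{th.plane}. For $d\geq3$ and fixed $n$, we have
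\[
\P_{\T_L}(|\cC_0|>n)\geq\frac{\E|\cC_0|-n}N\geq\frac12-\eps-\frac nN.
\]
Letting $L\to\infty$ and then $n\to\infty$ shows that, in the limit, $\cC_0$ is infinite with probability at least $\frac12-\eps$.
\end{proof}

\subsection{A double-dimer inequality.}\label{ss.IR}

\begin{proposition}\label{p.IR}
Let $U:\T_L\to\R$ satisfy $U(-x)=-U(x)$ and $|U|\leq bW$ for a constant $b$. Then
\[
\frac1N\sum_k|\hat U(k)|^2\,\hat G(k)^2\leq b^2.
\]
\end{proposition}

Regard a permutation as a perfect matching between two copies of $X$, with an edge from $x^{\rm out}$ to $\pi(x)^{\rm in}$. Superpose two independent permutations $\pi$ and $\pi'$, keeping parallel edges distinct. The resulting multigraph is a disjoint union of loops of even length, possibly of length two. For a real matrix $a$ and a loop $\gamma$, let $a(\gamma)$ be the sum of $a_{xy}$ over all edges $(x^{\rm out},y^{\rm in})$ of $\gamma$.

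The next identity is an instance of the path switching used for monomer--dimer systems and double dimers; see \cite{HL,QT2}. Our use of it is that its left side is nonnegative, while its last term is nonpositive for antisymmetric $a$.

\begin{lemma}\label{l.switch}
With $U_{xy}=a_{xy}W_{xy}$,
\[
\frac12\,\E\sum_\gamma a(\gamma)^2=\E\sum_xa_{x\pi(x)}^2+\sum_{x,y,x',y'}U_{xy}U_{x'y'}G_{xy'}G_{x'y}.
\]
\end{lemma}

\begin{proof}
Expand the squares and use the symmetry between $\pi$ and $\pi'$. It then remains to show that the last sum equals $\E\sum a_ea_{e'}$, where $e$ runs over the edges of $\pi$ and $e'$ over the other edges of the loop of $e$.

Cut each edge into an out-half and an in-half. Give the label $1$ to the half-edges of $\pi$ and the label $2$ to those of $\pi'$. Every vertex then carries one half-edge of each label.

Let $e=(x^{\rm out},y^{\rm in})$ and $e'=(x'^{\rm out},y'^{\rm in})$ be as above. Follow the loop from the middle of $e$, through $y^{\rm in}$, up to the middle of $e'$. Exchange the two labels along this arc. Every vertex still carries one half-edge of each label. The out-half and in-half of $e$ now have labels $(1,2)$, and those of $e'$ have labels $(2,1)$. Indeed, the arc enters an edge of $\pi'$ through its in-half and an edge of $\pi$ through its out-half.

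Every other edge has a single label. Those with label $1$ form a matching $M$ that misses exactly $x^{\rm out}$ and $y'^{\rm in}$. Those with label $2$ form a matching $M'$ that misses exactly $x'^{\rm out}$ and $y^{\rm in}$.

Conversely, take any $(e,e',M,M')$ of this form, labelled in this way. Along a loop, the label changes at each vertex and in the middle of $e$ and of $e'$. Each loop has an even number of vertices, so $e$ and $e'$ lie on the same loop. Exchanging the labels on the same arc gives back two perfect matchings, with $e$ in the first.

We have built a bijection that preserves the product of the edge weights. For given $e$ and $e'$, the total weight of its image is $W_{xy}W_{x'y'}G_{xy'}G_{x'y}(\per W)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.IR}]
Apply Lemma~\ref{l.switch} with $a_{xy}=U(x-y)/W(x-y)$, taken to be $0$ where $W$ vanishes. The first term on the right is at most $Nb^2$. Since $G$ is symmetric and $\hat U$ is purely imaginary, the second term is
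\[
\tr(UGUG)=\sum_k\hat U(k)^2\hat G(k)^2=-\sum_k|\hat U(k)|^2\hat G(k)^2.
\]
The left side is nonnegative, and the claim follows.
\end{proof}

\subsection{The nonzero modes are negligible.}\label{ss.modes}

\begin{proof}[Proof of Proposition~\ref{p.delta}]
We take $\ell$ large, and then $L$ large. Constants depend only on $w$ and $d$ unless indicated. Set
\[
t(k)=\ell\Big(\sum_{j=1}^d\sin^2k_j\Big)^{1/2}.
\]
Let $\sum'$ denote a sum over the $k$ with $t(k)>0$, that is, over $k\notin\{0,\pi\}^d$. The ratio $t(k)/\ell$ is comparable to the distance from $k$ to $\pi\Z^d$, which is either $0$ or at least $\pi/L$. Hence
\[
\#\{k:0<t(k)\leq r\}\leq CN(r/\ell)^d\qquad\text{for all }r>0.
\]
Put $p=2d+1$. Summing over dyadic values of $r$ gives
\begin{equation}\label{e.count}
\frac1N\sum_{0<t\leq1}t^{-2}+\frac1N\sum_{t>1}t^{-2p}\leq C\ell^{-d}.
\end{equation}
This is the only place where $d\geq3$ is used.

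Fix $\eps>0$. Write $w=w_1+w_2$, where $w_1$ is even, smooth and compactly supported in the open set $\{w>0\}$, and $\|w_2\|_{L^1}+\|w_2\|_{L^2}\leq\eps$. Let $W=W_1+W_2$ be the corresponding decomposition on $\T_L$.

\smallskip\noindent\textbf{Step 1. The smooth part.}
Let $\partial_jF(x)=\frac12(F(x+e_j)-F(x-e_j))$, with Fourier multiplier $i\sin k_j$. The functions $\ell\partial_jW_1$ and $(\ell\partial_j)^pW_1$ are odd. For large $\ell$ they are bounded in absolute value by $C_\eps W$, since $w$ is bounded below near the support of $w_1$. Applying Proposition~\ref{p.IR} to them and summing over $j$ yields
\[
\frac1N\sum_k(t^2+t^{2p})\,\hat W_1^2\,\hat G^2\leq C_\eps.
\]
By Cauchy--Schwarz and \eqref{e.count},
\begin{equation}\label{e.smooth}
\frac1N{\sum_k}'|\hat W_1|\,\hat G\leq C_\eps\ell^{-d/2}.
\end{equation}

\smallskip\noindent\textbf{Step 2. The remainder.}
Apply Proposition~\ref{p.IR} to $U(x)=s_xW(x)$. Here $s_{-x}=-s_x$, and the signs are independent and uniform over the pairs $\{x,-x\}$ with $x\neq-x$. Averaging over the signs gives
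\[
\frac1N\sum_k\psi(k)\hat G(k)^2\leq1,\qquad\text{where }\psi(k)=2\sum_xW(x)^2\sin^2(k\cdot x).
\]
We have $W\geq1/2$ on a centred box of odd side $n\geq c\ell$. Keeping only this box in the sum,
\[
\psi(k)\geq\frac{n^d}4\Big(1-\prod_{j=1}^d\frac{\sin nk_j}{n\sin k_j}\Big)\geq c\,\ell^d\min(1,t(k)^2).
\]
The last step is the elementary bound $|\frac{\sin nq}{n\sin q}|\leq1-c\min(1,n^2\sin^2q)$, valid for $n\geq3$.

By Cauchy--Schwarz, Parseval's identity and \eqref{e.count},
\begin{align}
\Big(\frac1N{\sum_k}'|\hat W_2|\,\hat G\Big)^2&\leq\frac C{\ell^dN}{\sum_k}'\frac{\hat W_2^2}{\min(1,t^2)}\notag\\
&\leq C\ell^{-d}\sum_xW_2(x)^2+C\Big(\ell^{-d}\sum_x|W_2(x)|\Big)^2.\label{e.rough}
\end{align}
Let $L\to\infty$ and then $\ell\to\infty$. The Riemann sums converge, because $w_2$ is continuous and $O(|x|^{-d-3})$. So the limit of the right side is at most $C\eps^2$.

\smallskip\noindent\textbf{Step 3. The corner modes.}
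Let $k\in\{0,\pi\}^d$ with $k_j=\pi$ for some $j$. Since $G\geq0$, we get $\hat G(k)\leq\hat G(0)\leq N/\rho$ from \eqref{e.sum}. Moreover
\[
\hat W(k)\leq\frac12\sum_x|W(x+e_j)-W(x)|=o(\ell^d)
\]
as $\ell\to\infty$, uniformly in $L$. There are fewer than $2^d$ such modes, so they contribute $o(1)$ to $\delta$.

Together with \eqref{e.smooth} and \eqref{e.rough}, this gives $\limsup_\ell\limsup_L\delta\leq C\eps$. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

\subsection{The angles align.}\label{ss.align}

\begin{proof}[Proof of Proposition~\ref{p.align}]
Let $\Phi=N^{-1}\sum_x\phi_x$ and $\tau=|\Phi|^2/\rho$. By Lemma~\ref{l.G}, the covariance of $\phi$ under $\av\cdot$ has Fourier transform $\hat W+\hat W^2\hat G$. Using \eqref{e.sum} and $\hat W\leq\rho$, we obtain
\begin{equation}\label{e.var}
\av{|\phi_x-\Phi|^2}\leq W(0)+\rho\delta,\qquad\av\tau\geq\frac{\rho\,\hat G(0)}N=1-\delta.
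\end{equation}

We next check that $\tau$ is rarely small. Under $\bE$, the variable $\xi=\Phi\sqrt{N/\rho}$ is a standard complex Gaussian, independent of $(\phi_x-\Phi)_x$. Given this vector, $H=|P(\xi)|^2$ for a polynomial $P$ of degree $N$. Averaging over the argument of $\xi$ turns $H$ into a nonnegative combination of the $|\xi|^{2j}$, $0\leq j\leq N$.

Under $\av\cdot$, the law of $N\tau=|\xi|^2$ is therefore a mixture of Gamma laws with unit scale and shape at most $N+1$. Hence $\av{\tau^2}\leq(N+1)(N+2)/N^2\leq1+5/N$. With \eqref{e.var}, this gives
\[
\av{\mathbf 1_{\tau<1/2}}\leq4\av{(\tau-1)^2}\leq8\delta+20/N.
\]

We always have $|e^{i\theta_x}-\Phi/|\Phi||\leq2|\phi_x-\Phi|/|\Phi|$. Splitting according to whether $\tau<1/2$, we get
\[
\Big\langle\Big|e^{i\theta_x}-\frac\Phi{|\Phi|}\Big|^2\Big\rangle\leq4\Big(8\delta+\frac{20}N\Big)+8\Big(\frac{W(0)}\rho+\delta\Big).
\]
The proposition follows, since $1-\cos2(\theta_x-\theta_y)\leq2|e^{i\theta_x}-e^{i\theta_y}|^2$.
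\end{proof}

\section{Power laws and a BKT transition on the square lattice}\label{s.BKT}

The two subsections below prove the two items of Theorem~\ref{th.BKT}.

\subsection{Complex rotations and the upper bound.}
When $W$ is bounded below, the complex rotation of McBryan and Spencer \cite{MS} sharpens Proposition~\ref{p.MW}. Put
\[
\cE'(f)=\sum_{x,y\in X}D_xW_{xy}\sinh^2(f_x-f_y).
\]

\begin{proposition}\label{p.MS}
Let $W$ be a weight matrix whose eigenvalues are at least $\lambda\in(0,1]$. Let $o\notin S$. Suppose that $f=0$ on $S$ and that $\sum_yW_{xy}(\cosh(f_x-f_y)-1)\leq\lambda/2$ for all $x$. Then, with $C$ universal,
\[
\P_{X,\kappa}(o\lr S)\leq2\kappa\exp\big(-2f_o+C\lambda^{-2}\cE'(f)\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th.BKT} i)]
The eigenvalue bound holds for every $X$, with $\lambda$ the minimum of the Fourier series of $W$. Take $o=0$, $S=X\setminus B_R$ and $f_x=\eta\log_+\frac R{1+|x|}$, where $\eta\leq1$. For $|x|\leq|y|$, the convexity of $\sinh$ on $[0,\infty)$ gives
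\[
|\sinh(f_x-f_y)|\leq\eta\,\frac{|x-y|}{1+|x|}\,\mathbf 1_{|x|<R}.
\]
So the condition on $f$ holds for small $\eta$, and $\cE'(f)\leq C\eta^2\log R$. Since $f_0=\eta\log R$, it suffices to take $\eta$ small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.MS}]
By \eqref{e.arm} we may fix $Y\ni o$ and restrict all matrices to $Y$, which preserves the hypotheses. For any real matrix $M$, let $\bE_M$ be the linear functional on polynomials in $(\phi,\bar\phi)$ defined by Wick's rule. The contraction of $\phi_x$ with $\bar\phi_y$ is $M_{xy}$, and the other contractions vanish. Thus $\bE_W=\bE$.

\smallskip\noindent\textbf{Step 1. Rotation.}
Let $P=e^{2i\theta_o}H=\phi_o^2\prod_{x\neq o}Q_x$ and $W^f_{xy}=e^{f_x}W_{xy}e^{-f_y}$. Replacing $W$ by $W^f$ amounts to the substitution $(\phi,\bar\phi)\mapsto(e^f\phi,e^{-f}\bar\phi)$. This fixes every $Q_x$, so
\begin{equation}\label{e.rot}
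\bE_{W^f}[P]=e^{2f_o}\bE[P]=e^{2f_o}Z\av{\cos2\theta_o}_{Y,S}.
\end{equation}

\smallskip\noindent\textbf{Step 2. Absolute values.}
Write $W^f=(W-\lambda)+V+A$, where
\[
V_{xy}=\lambda\mathbf 1_{x=y}+W_{xy}(\cosh(f_x-f_y)-1),\qquad A_{xy}=W_{xy}\sinh(f_x-f_y).
\]
The matrix $A$ is antisymmetric. The matrix $V$ is symmetric with eigenvalues at least $\lambda/2$. By a Neumann series, the absolute row sums of $V^{-1}$ are at most $2/\lambda$. The symmetric part of $(V+A)^{-1}$ is $M^{-1}$, where
\[
M=(V-A)V^{-1}(V+A)=V-AV^{-1}A
\]
is positive definite.

We can therefore compute $\bE_{W^f}[P]$ by writing $\phi=\chi+\zeta$. Here $\chi$ is a complex Gaussian vector of covariance $W-\lambda$, and $\zeta$ is integrated against the complex density
\[
\pi^{-|Y|}\det(V+A)^{-1}\exp\big(-\zeta^*(V+A)^{-1}\zeta\big).
\]
Taking absolute values and using $|P|=H$, we obtain
\begin{equation}\label{e.abs}
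|\bE_{W^f}[P]|\leq\frac{\det M}{\det(V+A)}\,\bE_{W+E}[H],\qquad E=M-\lambda.
\end{equation}

Let $\sigma_x=\sum_y|A_{xy}|$, so that $\sum_x\sigma_x^2\leq\cE'(f)$. The ratio of determinants equals $\det(1+\Gamma)$, where $\Gamma=V^{-1/2}AV^{-1/2}$. As $\Gamma$ is real and antisymmetric,
\begin{equation}\label{e.det}
\det(1+\Gamma)\leq\exp\big(\tfrac12\|\Gamma\|_{\rm HS}^2\big)\leq\exp\big(2\lambda^{-2}\cE'(f)\big).
\end{equation}
Using $\cosh-1\leq\sinh^2$ and the bound on the row sums of $V^{-1}$, we also have
\begin{equation}\label{e.E}
\sum_{x,y}|E_{xy}|\leq\cE'(f)+\sum_{x,y}\sigma_x|(V^{-1})_{xy}|\sigma_y\leq3\lambda^{-1}\cE'(f).
\end{equation}

\smallskip\noindent\textbf{Step 3. Removing the perturbation.}
Set $\tilde E_{xy}=|E_{xy}|+\mathbf 1_{x=y}\sum_z|E_{xz}|$. The polynomial $H$ has nonnegative coefficients in $(\phi,\bar\phi)$, so $\bE_{W+E}[H]\leq\bE_{W+\tilde E}[H]$.

The matrix $\tilde E$ is symmetric and diagonally dominant, with nonnegative entries. Hence $W+s\tilde E$ is a weight matrix for every $s\geq0$, and Lemma~\ref{l.mom} applies to it:
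\[
\frac d{ds}\log\bE_{W+s\tilde E}[H]=\frac14\sum_{x,y}\tilde E_{xy}\frac{\bE_{W+s\tilde E}[\nabla_x\cdot\nabla_yH]}{\bE_{W+s\tilde E}[H]}\leq C\sum_{x,y}|E_{xy}|.
\]
Integrating over $s\in[0,1]$ and using \eqref{e.E} gives $\bE_{W+E}[H]\leq Z\exp(C\lambda^{-1}\cE'(f))$. Combine this with \eqref{e.rot}, \eqref{e.abs} and \eqref{e.det}.
\end{proof}

\subsection{The massive free field and the lower bound.}
For the weights of item ii), $\phi$ is a massive two-component free field. As in \cite[Section 2.2]{AGS}, its angles given its norms form a ferromagnetic $XY$ model. Without the tilt, this model has exponential decay, a fact that \cite{AGS} uses to build a counterexample. We show that the tilt bounds the norms below by independent large variables, which produces a power law.

We need two published results.
\begin{itemize}
\item Ginibre's inequalities \cite{Gin}. Consider angles with density proportional to $\exp(\sum_{\{x,y\}}J_{xy}\cos(\theta_x-\theta_y))$, where $J\geq0$. For every integer vector $q$, the expectation $\av{\cos(q\cdot\theta)}^{XY}_J$ is nonnegative and nondecreasing in $J$.
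\item The theorem of Dario and Garban \cite[Theorem 1.1 and the remark following it]{DG}, which extends that of Fr\"ohlich and Spencer \cite{FS}. There are $\beta<\infty$, $p<1$ and $c>0$ with the following property. Let $(\omega_x)$ be i.i.d.\ Bernoulli variables of mean $p$, and let $J_{xy}=\beta\omega_x\omega_y$ on the edges of $\Lambda_n$. Then $\lim_n\E\av{\cos(\theta_0-\theta_x)}^{XY}_J\geq c/|x|$ for all $x\neq0$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{th.BKT} ii)]
We have $\sum_xg_m(x)=m^{-2}$ and $g_m(0)\geq(4+m^2)^{-1}$. Thus $\sum_{x\neq0}W(x)\leq4/m^2$. Replacing $\cC_0$ by fixed points, as in \cite{GRU}, gives $\P_X(|\cC_0|=j)\leq(4/m^2)^{j-1}$. This settles the case $m>2$.

Now let $m$ be small and $X=\Lambda_n$. By recurrence, $g_m(0)\to\infty$ as $m\to0$. Multiplying $W$ by a constant does not change $\P_X$, so we may take $W_{xy}=g_m(x-y)$. Write $\av\cdot=\av\cdot_{X,\emptyset}$.

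\smallskip\noindent\textbf{Step 1. The norms dominate independent variables.}
Let $h\geq0$ be a function on $X$, viewed as a diagonal matrix. Gaussian integration gives
\[
\big\langle e^{-\sum_zh_z|\phi_z|^2}\big\rangle=\bE\big[e^{-\sum_zh_z|\phi_z|^2}\big]\sum_\pi\P_X(\pi)\prod_x\frac{(m^2-\Delta+h)^{-1}(x,\pi(x))}{W_{x\pi(x)}}.
\]
By the Feynman--Kac formula, $(m^2-\Delta+h)^{-1}(x,y)/W_{xy}$ is the Laplace transform of a nonnegative field $\mathcal L^{x,y}$, the occupation time of a walk from $x$ to $y$. So under $\av\cdot$, the field $|\phi|^2$ stochastically dominates $\sum_x\mathcal L^{x,\pi(x)}$, whose terms are independent given $\pi$. This is Dynkin's isomorphism \cite{Dyn}.

For $h=s\mathbf 1_x$, the resolvent identity shows that this Laplace transform equals $(1+sg_m(0))^{-1}$, whatever $y$ is. Hence the variables $\mathcal L^{x,\pi(x)}(x)$ are i.i.d.\ exponential with mean $g_m(0)$. If $m$ is so small that $e^{-\beta/g_m(0)}\geq p$, the set $\{x:|\phi_x|^2\geq\beta\}$ dominates site percolation of parameter $p$.

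\smallskip\noindent\textbf{Step 2. The angles given the norms.}
The tilt depends only on the norms. Given the norms, the angles therefore form an $XY$ model with couplings $J_{xy}=-2(W^{-1})_{xy}|\phi_x||\phi_y|$. The matrix $W^{-1}$ is the Schur complement of $m^2-\Delta$ on $X$. So $-(W^{-1})_{xy}$ is nonnegative for $x\neq y$, and is at least $1$ for neighbours.

Take two independent $XY$ models $\theta,\theta'$ with couplings $J/2$. Add a coupling between $\theta_z$ and $\theta'_z$ at every $z$, and let it increase to infinity. Ginibre's inequality for $\cos(\theta_0-\theta_x+\theta'_0-\theta'_x)$ then yields
\[
\av{\cos2(\theta_0-\theta_x)}^{XY}_J\geq\big(\av{\cos(\theta_0-\theta_x)}^{XY}_{J/2}\big)^2.
\]
Average this over the norms and use Jensen's inequality. By Step 1 and monotonicity in the couplings, the Dario--Garban bound applies to the average of $\av{\cos(\theta_0-\theta_x)}^{XY}_{J/2}$. With \eqref{e.two} we conclude that
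\[
\liminf_{n\to\infty}\P_{\Lambda_n}(0\lr x)\geq\tfrac12(c/|x|)^2.\qedhere
\]
\end{proof}

\end{document}
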